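\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\newcommand{\Rm}{\mathbf{Rm}}
\newcommand{\Rc}{\mathbf{Rc}}
\newcommand{\Sc}{\mathbf{R}}
\newcommand{\dvol}{\,\mathrm{d}V}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathsf{V}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\title{On the diameter growth of type-III Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a type-III Ricci flow on a closed $m$-dimensional manifold we prove two estimates, with no further hypothesis: (1) the time-$t$ slice contains at most $O((\ln t)^{m-1})$ points at mutual distance at least $t^{1/2}$, so its diameter is $O(t^{1/2}(\ln t)^{m-1})$; (2) uniformly in $t$, at most $O(|\ln v|^{m-1})$ of these points have volume ratio at least $v$. The exponent in the first count cannot be lowered below $\lfloor m/3\rfloor$. The proofs rest on a family of expander entropies adapted to collapsing of arbitrary nilpotent type and varying rank.
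\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $g(t)$, $t\ge t_0>0$, solve the Ricci flow equation $\partial_tg=-2\Rc$ on a closed connected manifold $M$ of dimension $m\ge2$. The flow is \emph{type-III} if, for some constant $K$,
\begin{equation}\label{eq:III}
\forall t\ge t_0,\qquad \sup_M|\Rm_{g(t)}|\ \le\ K/t.
\end{equation}
The rescaled slices $(M,t^{-1}g(t))$ then have bounded curvature, but they may collapse, and they may become long.

Much of what is known about these slices needs the second hypothesis $\diam(M,g(t))=O(t^{1/2})$. Under both hypotheses, Lott \cite{Lott10} identified the blowdown limits in dimension three, and Huang \cite[Theorem 1.3]{Huang} gave a non-collapsing criterion in higher dimensions in terms of the $\bmu_+$-functional of Feldman, Ilmanen and Ni \cite{FIN}. In dimension three, Bamler \cite{Bamler} proved that (\ref{eq:III}) is automatic. The diameter has been harder to control. The bound $O(t^{1/2})$ is known for certain symmetric flows, such as invariant flows on torus bundles over a circle \cite{LS}; see also \cite{Wood} for nilpotent fibers. Lott \cite{Lott26} recently proved it for all immortal flows on three-manifolds of Euclidean, Nil or Sol type. As he explains there, the difficulty is that a collapsed flow is only approximately symmetric, and the errors accumulate over infinitely many time scales.

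For a general type-III flow, integrating the equation only bounds the diameter by $t^{C(m)K}$. We show that the rate $t^{1/2}$ is always correct up to logarithms. Let
\[
\V(x,t)\ :=\ t^{-m/2}\,|B_{g(t)}(x,t^{1/2})|_{g(t)}
\]
be the volume ratio. Let $N(t,v)$ be the largest number of points with $\V(\cdot,t)\ge v$ and mutual $g(t)$-distances at least $t^{1/2}$, and put $N(t):=N(t,0)$. Our first result is the following.

\begin{theorem}[Diameter growth]\label{thm:main1}
There is a constant $C=C(m,K)$ such that every Ricci flow satisfying (\ref{eq:III}) obeys
\[
\forall t\ge t_0,\qquad N(t)\ \le\ C\,N(t_0)\,\big(1+\ln (t/t_0)\big)^{m-1}.
\]
In particular, $\diam(M,g(t))\le 2t^{1/2}N(t)=O\big(t^{1/2}(\ln t)^{m-1}\big)$.
\end{theorem}

The initial metric enters only through $N(t_0)$, so it may be arbitrarily collapsed. With \cite[Corollary 1.2]{Bamler} we obtain a statement that covers all geometric types, as well as the non-geometric manifolds.

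\begin{corollary}
Every immortal Ricci flow on a closed connected three-manifold has diameter $O(t^{1/2}(\ln t)^2)$.
\end{corollary}

Logarithms are necessary, and the exponent in the bound for $N(t)$ is optimal up to a factor of about three.

\begin{proposition}\label{prop:lower}
For each $m\ge3$ there is a closed $m$-dimensional type-III Ricci flow with $\diam(M,g(t))\ge c\,t^{1/2}\ln t$ and $N(t)\ge c\,(\ln t)^{\lfloor m/3\rfloor}$ for some $c>0$ and all large $t$.
\end{proposition}

We do not determine the best exponent. In particular, our method does not decide whether the diameter is always $O(t^{1/2}\ln t)$.

Our second result is independent of time. In a product of $p$ finite-volume hyperbolic surfaces with cusps, the number of disjoint unit balls of volume at least $v$ is of order $|\ln v|^p$. An upper bound of the same form holds along every type-III flow.

\begin{theorem}[Size of the collapsed part]\label{thm:main2}
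There is a constant $C=C(m,K)$ such that every Ricci flow satisfying (\ref{eq:III}) obeys, for all $t\ge t_0$ and $v\in(0,1]$,
\begin{align*}
N(t,v)\ &\le\ C\,N(t_0)\,(1+|\ln v|)^{m-1},\\
t^{-m/2}\,|\{\V(\cdot,t)\le v\}|_{g(t)}\ &\le\ C\,N(t_0)\,v\,(1+|\ln v|)^{m-1}.
\end{align*}
\end{theorem}

Let us describe the proof. We work with the rescaled metrics $g_s=t^{-1}g(t)$, where $s=\ln(t/t_0)-2$. The short loops at a point have successive minima $\lambda_1\le\dots\le\lambda_m$, which we truncate at a small constant $\rho$ (see \S3). Their product is comparable to $\V$, so $N(t)$ is comparable to $\int_M(\lambda_1\cdots\lambda_m)^{-1}\dvol$. The functional $\bmu_+$ controls only $\int_M1\dvol$. We interpolate between the two.

\begin{theorem}[Entropy inequality]\label{thm:entropy}
There are $c,C,\Lambda>0$, depending only on $m$ and $K$, with the following property. Put $\lambda_{m+1}=\rho$ and $\mathcal{B}_k=\{\lambda_{k+1}<\Lambda\lambda_k\}$. Given $\theta_0,\dots,\theta_m\ge0$ with sum $1$, let $\Theta$ be the second largest of them, and let
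\[
w\ :=\ \prod_{k=1}^m(\lambda_1\cdots\lambda_k)^{-\theta_k}.
\]
Then there is a locally Lipschitz function $Z(s)$, $s\ge0$, with $c\int_Mw\dvol\le Z\le C\int_Mw\dvol$ and
\begin{equation}\label{eq:entropy}
Z'\ \le\ -c\,\Theta\,Z+C\sum_{k=1}^m\theta_k\int_M\big(\mathbf{1}_{\mathcal{B}_k}+\lambda_k\big)\,w\dvol\qquad\text{for a.e. }s.
\end{equation}
\end{theorem}

The error terms in (\ref{eq:entropy}) are dominated by integrals of the same kind with other exponents. This gives a closed system of differential inequalities, solved in \S6. The idea of using such a system comes from the work of Eskin, Margulis and Mozes on the space of lattices \cite{EMM,EM}.

The function $-\ln Z$ is the $\bmu_+$-functional with a potential added. Where $\lambda_k\ll\lambda_{k+1}$, the first $k$ loops generate an approximate nilpotent algebra of Killing fields, and the potential is a function of their Gram matrix. The first candidate is the logarithm of the orbit volume minus the orbit scalar curvature. For exactly invariant flows this yields Lott's functional \cite{Lott10}, whose monotonicity for nilpotent bundles with zero bundle curvature was discovered by Gindi \cite{Gindi}. For the bundle curvature to contribute with the right sign, we need a potential whose gradient is positive definite. The $\beta$-volume of B\"ohm and Lafuente \cite{BL} has this property, but it depends discontinuously on the Lie bracket. In \S4 we show that a Moreau--Yosida regularization of the first candidate is smooth in the bracket and has positive gradient.

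After the background in \S2, we construct the almost Killing fields in \S3 and the regularized function in \S4. In \S5 we deal with singular orbits and glue the local potentials. Theorems \ref{thm:entropy}, \ref{thm:main1} and \ref{thm:main2} are proven in \S6. In \S7 we prove Proposition \ref{prop:lower} and give an application to Einstein manifolds.

\section{Background}

\subsection{The rescaled flow}
The metrics $g_s$ satisfy
\begin{equation}\label{eq:flow}
\partial_sg\ =\ -2\Rc-g,
\end{equation}
and by Shi's estimates \cite{Shi} all derivatives of their curvature are bounded in terms of $m$ and $K$ for $s\ge-1$. Now $\V$ is the volume of a unit ball. By the Bishop--Gromov inequality, $\V\le C$, the values of $\V$ at points within distance $2$ are comparable, and
\begin{equation}\label{eq:N}
N(t)\ \approx\ \int_M\V^{-1}\dvol,\qquad v^aN(t,v)\ \le\ C\int_M\V^{a-1}\dvol\quad(0\le a\le1).
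\end{equation}
The metrics $g_s$ with $-2\le s\le0$ are uniformly equivalent, so for them $N(t)\approx N(t_0)$ and the main theorems hold. We therefore consider $s\ge0$.

\subsection{Local covers}
We recall some standard facts; see \cite{BK,CFG}. Fix a small $r=r(m,K)>0$. The \emph{chart} at $(q,\sigma)$, $\sigma\ge-r$, is the $g_\sigma$-exponential map $\pi:B_{1000r}\subset\mathbb{R}^m\to M$ at $q$. It is a local diffeomorphism. For $|s-\sigma|\le2r$ the metrics $\pi^*g_s$, still denoted by $g_s$, are within a factor $2$ of the Euclidean metric and have all derivatives uniformly bounded.

Each $y\in\pi^{-1}(q)\cap B_{10r}$ determines a unique \emph{deck transformation} $\gamma:B_{100r}\to B_{1000r}$ with $\pi\gamma=\pi$ and $\gamma(0)=y$. There are finitely many of these. They are isometries of all the $g_s$, and they preserve all functions pulled back from $M$. Put
\[
X_\gamma(x):=\gamma(x)-x,\qquad \xi(\gamma):=(X_\gamma(0),\partial X_\gamma(0)),\qquad\|\gamma\|:=|\xi(\gamma)|.
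\]
Both $\gamma$ and the identity solve the second order equation expressing that a map preserves the Levi-Civita connection. Gronwall's inequality therefore gives $X_\gamma=O(\|\gamma\|)$.

A \emph{word} is a composition $\omega=\eta_1^{\pm1}\cdots\eta_p^{\pm1}$ of deck transformations, and its \emph{length} is $\ell(\omega)=\sum\|\eta_i\|$. We only use words of small length, for which all compositions are defined near the origin and determine deck transformations. Taylor expansion gives
\begin{align}
X_\omega\ &=\ \textstyle\sum\pm X_{\eta_i}+O(\ell(\omega)^2),\label{eq:word}\\
X_{\gamma\eta\gamma^{-1}\eta^{-1}}\ &=\ [X_\eta,X_\gamma]+O\big(\|\gamma\|\|\eta\|(\|\gamma\|+\|\eta\|)\big).\label{eq:comm}
\end{align}

The chart $\pi'$ at $(q',\sigma')$ is a \emph{neighbor} of $\pi$ if $|\sigma-\sigma'|\le2r$ and $q'=\pi(z)$ for some $z\in B_{5r}$. There is then a transition map $F$ with $\pi F=\pi'$ and $F(0)=z$. It is an isometry of all the $g_s$ and has bounded derivatives. Conjugation by $F$ identifies the small deck transformations of the two charts and changes their norms by a bounded factor. Moreover $F_*X_\gamma=X_{F\gamma F^{-1}}+O(\|\gamma\|^2)$. We suppress $F$ from the notation.

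\subsection{The expander entropy with a potential}
Let $\psi$ be smooth on $M\times[0,\infty)$. For smooth probability densities $u=e^{-f}$ on $(M,g_s)$, put
\[
\mathcal{W}_\psi(s,u):=\int_M\big(|\nabla f|^2+\Sc-f+2\psi\big)u\dvol,\qquad\bmu_\psi(s):=\inf_u\mathcal{W}_\psi(s,u).
\]
For $\psi=0$ these are $\mathcal{W}_+$ and $\bmu_+$, up to an additive constant. As in \cite[Theorem 1.7]{FIN} and \cite{Rothaus}, with $\Sc+2\psi$ in place of $\Sc$, the infimum is attained by a smooth positive $u$, and
\begin{equation}\label{eq:EL}
2\Delta f-|\nabla f|^2+\Sc+2\psi-f\ =\ \bmu_\psi.
\end{equation}
For any function $f$ we write
\[
A:=\Rc+\nabla^2f+\tfrac12g,\qquad \D\phi:=(\Delta-\partial_s)\phi+2\big(\partial_s\phi-\langle\nabla f,\nabla\phi\rangle\big).
\]

\begin{lemma}\label{lem:deriv}
The function $\bmu_\psi$ is locally Lipschitz. For a.e. $s$, with $u=e^{-f}$ a minimizer,
\[
\bmu_\psi'(s)\ =\ 2\int_M\big(|A|^2+\D\psi\big)u\dvol.
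\]
\end{lemma}

\begin{proof}
On a compact time interval the minimizers have $\int|\nabla f|^2u\dvol$ bounded, by Jensen's inequality. Using the same measure $u\dvol$ at nearby times shows that $\bmu_\psi$ is Lipschitz. At a time of differentiability, extend $u$ to a smooth family of probability densities with $\partial_su=-\Delta u+(\Sc+\frac m2)u$ at that time. Then $\mathcal{W}_\psi$ touches $\bmu_\psi$ from above, so their derivatives agree. By the monotonicity formula of \cite{FIN}, the terms not involving $\psi$ contribute $2\int|A|^2u\dvol$. Finally,
\[
\frac{d}{ds}\int\psi u\dvol=\int(\partial_s\psi-\Delta\psi)u\dvol=\int\D\psi\,u\dvol,
\]
since $\int\Delta\psi\,u\dvol=\int\langle\nabla f,\nabla\psi\rangle u\dvol$.
\end{proof}

\subsection*{Notational conventions}
The letters $c,C$ denote positive constants depending only on $m$ and $K$, and $a\approx b$ means $ca\le b\le Ca$. In a chart, $O(\eps)$ denotes a quantity whose $C^p$ norm on $B_{50r}$, for $|s-\sigma|\le2r$, is at most $C_p\eps$ for each $p$. A subscript $\delta$ allows dependence on the parameter $\delta$ of \S5. Endomorphisms carry the Hilbert--Schmidt norm.

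\section{Short bases and almost Killing fields}
The material of this section goes back to Gromov's theory of almost flat manifolds \cite{BK}. We give proofs because we need errors that are linear in the lengths of the loops.

\subsection{Short bases}
\begin{lemma}\label{lem:basis}
There are $\rho_0,C_0>0$ such that every chart has deck transformations $\gamma_1,\dots,\gamma_l$, with $l\ge0$ and $0<\|\gamma_1\|\le\dots\le\|\gamma_l\|$, satisfying:
\begin{enumerate}
\item $|\sum a_i\xi(\gamma_i)|\ge C_0^{-1}\sum|a_i|\|\gamma_i\|$ for all real $a_i$;
\item every $\gamma$ with $\|\gamma\|\le\rho_0$ is a word in the $\gamma_i$ of length at most $C_0\|\gamma\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a family $\{\gamma_i\}$, call $\gamma$ \emph{missed} if $\dist(\xi(\gamma),\sum\mathbb{Z}\xi(\gamma_i))>\frac12\|\gamma\|$. It suffices to find a family satisfying (1) that misses no $\gamma$ of norm at most $\rho_0$. Indeed, after decreasing $\rho_0$, (1) and (\ref{eq:word}) then give, for each such $\gamma$, a word $\omega$ with $\ell(\omega)\le C\|\gamma\|$ and $\|\omega^{-1}\gamma\|\le\frac23\|\gamma\|$. Iteration ends at the identity and proves (2).

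Suppose that for each $\nu$ there is a chart with no such family for $C_0=\nu$ and $\rho_0=1/\nu$. Passing to subsequences, we build families in these charts in stages, starting from the empty family. At each stage, the unit vectors $\xi(\gamma_i)/\|\gamma_i\|$ converge to a basis of a subspace $E$, so (1) holds for large $\nu$. Hence the least norm $r_\nu$ of a missed element is at most $1/\nu$. We also maintain the property that $\|\gamma_i\|/r_\nu\to0$ for all members of the family.

The sets $\{\xi(\gamma)/r_\nu\}$, with $\gamma$ ranging over all deck transformations, subconverge to a closed set $\Sigma$. The lattices $r_\nu^{-1}\sum\mathbb{Z}\xi(\gamma_i)$ converge to $E$. By (\ref{eq:word}), $\Sigma$ is an additive group containing $E$. Each $y\in\Sigma$ with $|y|<1$ has $\dist(y,E)\le|y|/2$, while some unit vector of $\Sigma$ has distance at least $\frac12$ from $E$. So $\Sigma\cap E^\perp$ is a nonzero discrete group, and $\Sigma=E\oplus(\Sigma\cap E^\perp)$.

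Add to the family elements whose vectors $\xi/r_\nu$ converge to a $\mathbb{Z}$-basis of $\Sigma\cap E^\perp$. The rescaled lattices of the new family converge to $\Sigma$, so the least norm of an element that is still missed is much larger than $r_\nu$. We have thus reached a new stage with a larger $E$. This cannot go on indefinitely, which is a contradiction.
\end{proof}

We fix such a \emph{short basis} in every chart, measurably in $(q,\sigma)$.

\subsection{Almost Killing fields}
Put $Y_i:=X_{\gamma_i}/\|\gamma_i\|$. These fields do not depend on $s$. For a given $k$, consider the $k\times k$ matrices
\[
G_{ij}:=\langle Y_i,Y_j\rangle_{g_s},\qquad P_{ij}:=\langle\nabla Y_i,\nabla Y_j\rangle_{g_s}.
\]

\begin{lemma}\label{lem:Killing}
If $\eps:=\|\gamma_k\|$ is sufficiently small, then for $i,j\le k$:
\begin{enumerate}
\item $\mathcal{L}_{Y_i}g_s=O(\eps)$, and $\|Y_if\|_{C^1}\le C\eps\|\nabla f\|_{C^2}$ for every $f\in C^\infty(M)$;
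\item $cI\le G+P\le CI$;
\item $[Y_i,Y_j]=\sum_p\mu_{ij}^pY_p+O(\eps)$, where the $\mu_{ij}^p=-\mu_{ji}^p$ are bounded constants that vanish unless $p<\min\{i,j\}$ and satisfy the Jacobi identity up to $O(\eps)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Expanding $\gamma_i^*g_s=g_s$ and $f\circ\gamma_i=f$ to first order gives (1). Lemma \ref{lem:basis}(1) gives (2) at the origin. A combination $Y=\sum a_iY_i$ satisfies $\nabla^2Y=\Rm*Y+O(\eps|a|)$ by (1), and this propagates (2) to the whole ball.

By (\ref{eq:comm}) and Lemma \ref{lem:basis}(2), the commutator of $\gamma_i$ and $\gamma_j$ is a word of length at most $C\|\gamma_i\|\|\gamma_j\|$. This is less than both norms, so only letters $\gamma_p$ with $p<\min\{i,j\}$ occur. Apply (\ref{eq:word}) and divide by $\|\gamma_i\|\|\gamma_j\|$ to get the formula in (3). The Jacobi identity for vector fields, together with (2), gives the last claim.
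\end{proof}

\subsection{The successive minima}
For a small constant $\rho$, put $\lambda_i:=\min\{\|\gamma_i\|,\rho\}$ for $i\le l$, and $\lambda_i:=\rho$ for $i>l$. We regard the $\lambda_i$ as functions of the center $(q,\sigma)$.

\begin{proposition}\label{prop:minima}
The constant $\rho=\rho(m,K)\in(0,1)$ can be chosen so that:
\begin{enumerate}
\item $\lambda_{m+1}=\rho$, and if $\lambda_m(q,\sigma)<\rho$ for some $q$, then $\diam(M,g_\sigma)<1$;
\item $\V\approx\lambda_1\cdots\lambda_m$;
\item in neighboring charts, $\lambda_i\approx\lambda_i'$;
\item if moreover $\lambda_{k+1}/\lambda_k$ is sufficiently large, then $Y_p'=\sum_{i\le k}Q_{ip}Y_i+O(\lambda_k)$ for $p\le k$, where $Q$ is a constant matrix, $Q^{\pm1}$ are bounded, and $|\det Q|=\prod_{i\le k}\lambda_i/\lambda_i'$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Along a sequence of charts with $\|\gamma_k\|\to0$, the fields $Y_1,\dots,Y_k$ subconverge to a basis of a nilpotent Lie algebra $\mathfrak{n}$ of Killing fields. Let $\mathfrak{z}$ consist of those vanishing at a point $x$. For $Y\in\mathfrak{z}$, the map $\mathrm{ad}_Y$ is nilpotent, and it is skew-symmetric for the inner product $(G+P)(x)$. So it is zero. Thus $Y\mapsto\nabla Y(x)$ embeds $\mathfrak{z}$ as an abelian algebra of rotations of $\mathfrak{n}(x)^\perp$. This gives $2\dim\mathfrak{z}\le m-(k-\dim\mathfrak{z})$, that is, $k+\dim\mathfrak{z}\le m$.

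Hence $\lambda_{m+1}=\rho$ for small $\rho$, and if $\lambda_m<\rho$ then $Y_1,\dots,Y_m$ form a frame with bounded inverse. In that case, each $y\in B_r$ with $|y|\ge C\rho$ is moved closer to the origin by some $\gamma_i^{\pm1}$. So $B(q,r)\subset B(q,C\rho)$, and $M=B(q,C\rho)$ by connectedness.

(2) Consider words in the $\gamma_i$ of length at most $C\rho$. As in the proof of Lemma \ref{lem:Killing}, moving a letter $\gamma_i^{\pm1}$ to the left past a word in $\gamma_1,\dots,\gamma_{i-1}$ multiplies the length of that word by at most $1+C\|\gamma_i\|$. A word $\omega$ has at most $\ell(\omega)/\|\gamma_i\|$ letters $\gamma_i^{\pm1}$. By downward induction on $i$, it equals an ordered word $\gamma_l^{n_l}\cdots\gamma_1^{n_1}$ of length at most $C\ell(\omega)$, and the exponent sum of its highest letter is unchanged.

An ordered word of small length $\ell>0$ has norm at least $\ell/C_0-C\ell^2>0$. If two distinct short ordered words represented the same element, then cancelling their common initial part and ordering their quotient would contradict this. It follows that
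\[
\#\{\gamma:\|\gamma\|\le\rho\}\ \approx\ \prod_{i\le l}\max\{1,\rho/\|\gamma_i\|\}\ \approx\ (\lambda_1\cdots\lambda_m)^{-1}.
\]
All $\xi(\gamma)$ lie in a bounded set, and $\|\gamma^{-1}\eta\|\le C|\xi(\gamma)-\xi(\eta)|$ when the right side is small. So the total number of deck transformations is comparable to the same quantity. Each point of $B(q,r)$ has at most this total number of lifts in $B_r$, and at least $\#\{\gamma:\|\gamma\|\le\rho\}$ lifts in $B_{2r}$. This proves (2).

(3) Suppose $\lambda_i'<\rho$. Each $\gamma_p'$ with $p\le i$ is a word in the $\gamma_j$ of length at most $C\lambda_p'$. By (\ref{eq:word}), there are integers $n_{jp}$ with
\begin{equation}\label{eq:change}
Y_p'=\sum_jn_{jp}\frac{\|\gamma_j\|}{\lambda_p'}\,Y_j+O(\lambda_p'),\qquad\sum_j|n_{jp}|\|\gamma_j\|\le C\lambda_p'.
\end{equation}
Since $Y_1',\dots,Y_i'$ are uniformly independent, at least $i$ indices $j$ occur. So $\lambda_i\le C\lambda_i'$, which is also trivially true if $\lambda_i'=\rho$. The reverse inequality follows in the same way.

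(4) Now only indices $j\le k$ occur in (\ref{eq:change}) for $p\le k$. This defines a bounded matrix $Q$ with $\det Q=\det(n_{jp})\prod\lambda_i/\lambda_i'$. Exchanging the charts gives $Q'$ and $(n'_{jp})$ with $QQ'=I+O(\lambda_k)$. The integer $\det(n_{jp})\det(n_{jp}')=\det QQ'$ must then equal $1$.
\end{proof}

\section{A convex function with positive gradient}
Let $\mathcal{P}$ be the space of inner products $G$ on $\mathbb{R}^k$, $1\le k\le m$. We identify a tangent vector $h$ at $G$ with the $G$-symmetric endomorphism $S=\frac12G^{-1}h$, of norm $|S|$. Then $\mathcal{P}$ is a Hadamard manifold, and its geodesics through $G=I$ are $t\mapsto e^{2tS}$. For a function $\Phi$ with gradient $T$ at $I$, and a curve $G_t$ with $G_0=I$,
\begin{equation}\label{eq:chain}
\frac{d}{dt}\Big|_0\Phi(G_t)=\tfrac12\langle T,\dot G\rangle,\qquad\frac{d^2}{dt^2}\Big|_0\Phi(G_t)=\Hess\Phi(\dot G,\dot G)+\tfrac12\langle T,\ddot G-\dot G^2\rangle.
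\end{equation}

Let $\mu$ be any skew bilinear map $\mathbb{R}^k\times\mathbb{R}^k\to\mathbb{R}^k$, with coefficients $\mu_{ij}^p$ in a $G$-orthonormal basis. Endomorphisms act by $E\cdot\mu=E\mu-\mu(E\,\cdot,\cdot)-\mu(\cdot,E\,\cdot)$. Define a symmetric endomorphism $\Rc_\mu$ by $\langle\Rc_\mu,S\rangle=\frac14\langle S\cdot\mu,\mu\rangle$ for all symmetric $S$. Then
\begin{equation}\label{eq:Ric}
(\Rc_\mu)_{ii}=-\tfrac12\sum_{j,p}(\mu_{ij}^p)^2+\tfrac14\sum_{j,p}(\mu_{jp}^i)^2,\qquad\tr\Rc_\mu=-\tfrac14|\mu|_G^2.
\end{equation}
For a nilpotent Lie bracket this is the Ricci curvature of the left invariant metric. The function
\[
\Psi(G):=\tfrac14\ln\det G+\tfrac18|\mu|_G^2
\]
is convex, since along a geodesic it is a linear function plus a sum of exponentials. Its gradient is $\nabla\Psi=\frac12I+\Rc_\mu$. For $\tau>0$, consider its Moreau--Yosida regularization (see \cite{Bacak})
\[
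\Phi(G)=\Phi(G,\mu):=\min_{G'\in\mathcal{P}}\Big\{\Psi(G')+\frac{d(G,G')^2}{2\tau}\Big\},\qquad T:=\nabla\Phi(G).
\]

\begin{proposition}\label{prop:Phi}
The function $\Phi$ is smooth in $(G,\mu)$ and convex in $G$. A change of basis $Q$, applied to both $G$ and $\mu$, changes it by $\frac12\ln|\det Q|$. It satisfies
\begin{equation}\label{eq:HJ}
\big\langle\tfrac12I+\Rc_\mu,\,T\big\rangle\ \ge\ |T|^2.
\end{equation}
Moreover, there are $c_1\in(0,1)$ and $C_1>1$, depending only on $m$, such that if $\mu$ is a nilpotent Lie bracket and $\tau\ge C_1\ln(2+|\mu|_G)$, then
\[
c_1I<T<C_1I\qquad\text{and}\qquad\big|\Phi(G)-\tfrac14\ln\det G\big|\le C\tau.
\]
\end{proposition}

\begin{proof}
The expression being minimized is jointly convex in $(G,G')$ and uniformly convex in $G'$. So $\Phi$ is convex, and the minimizer $G'$ is unique and depends smoothly on $(G,\mu)$. The behavior under a change of basis is inherited from $\Psi$.

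The geodesic from $G'$ with velocity $\nabla\Psi(G')$ reaches $G$ at time $\tau$, with final velocity $T$. The derivative of $\Psi$ along this geodesic is nondecreasing and starts at $|T|^2$. This is (\ref{eq:HJ}).

Choose a $G'$-orthonormal basis $e_i$ diagonalizing $\nabla\Psi(G')$, and take the coefficients $\mu_{ij}^p$ and $\Rc_\mu$ with respect to it. Then $T=\mathrm{diag}(T_i)=\frac12I+\Rc_\mu$, and
\begin{equation}\label{eq:exp}
|\mu|_G^2=\sum(\mu_{ij}^p)^2e^{2\tau(T_p-T_i-T_j)},\qquad|T|^2=\tfrac12\tr T+\tfrac14\sum(\mu_{ij}^p)^2(T_p-T_i-T_j).
\end{equation}
Suppose $\tau\ge\nu\ln(2+|\mu|_G)$ with $\nu\ge2$, so that $|\mu|_G^2\le e^{2\tau/\nu}$. In the last sum, the terms with $T_p-T_i-T_j>1$ add up to at most $e^{2\tau/\nu}e^{-2\tau}\le1$. The others add up to at most $|\mu|_{G'}^2=2k-4\tr T$. Hence $|T|$ and $|\mu|_{G'}$ are bounded in terms of $m$. Since $\Phi(G)=\frac14\ln\det G-\frac\tau2\tr T+\frac18|\mu|^2_{G'}+\frac\tau2|T|^2$, the estimate for $\Phi$ follows.

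It remains to bound $T$ from below; here we adapt an argument of Lauret \cite{Lauret}. If the bound fails, we may let $\nu\to\infty$ and pass to a limit. We obtain a nilpotent Lie bracket $\mu$ such that $T=\frac12I+\Rc_\mu$ is diagonal, some $T_i\le0$, and, by (\ref{eq:exp}), $\mu_{ij}^p=0$ whenever $T_p>T_i+T_j$. Let $E=\mu(e_i,\cdot)$. As $E$ is a derivation,
\[
\tfrac14|E^*\cdot\mu|^2=\langle\Rc_\mu,[E,E^*]\rangle=\langle T,[E,E^*]\rangle=\sum_{j,p}(T_p-T_j)(\mu_{ij}^p)^2\le T_i|E|^2\le0.
\]
So $E^*$ is a derivation too, and it preserves the lower central series. Since $E$ maps each term of this series into the next, $E^*E$ is nilpotent, and so $E=0$. Now (\ref{eq:Ric}) gives $T_i\ge\frac12$, a contradiction.
\end{proof}

\section{Construction of the potentials}
Let $\mathcal{S}_k$ be the set of symmetric endomorphisms of a tangent space that have rank $k$ and whose nonzero eigenvalues are at least $c_1$. Put $D_k(A):=\min\{\dist(A,\mathcal{S}_k),c_1\}^2$. Different sets $\mathcal{S}_k$ are at distance at least $c_1$, so
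\begin{equation}\label{eq:sep}
D_j(A)+D_k(A)\ \ge\ c_1^2/4\qquad(j\ne k).
\end{equation}
This section is devoted to the following statement.

\begin{proposition}\label{prop:potential}
For every sufficiently small $\delta>0$ there are $\Lambda=\Lambda(m,K,\delta)$ and smooth functions $\psi_1,\dots,\psi_m$ on $M\times[0,\infty)$ such that:
\begin{enumerate}
\item $|2\psi_k-\ln(\lambda_1\cdots\lambda_k)|\le C|\ln\delta|$, with $C$ independent of $\delta$;
\item $|\partial_s\psi_k|+|\nabla\psi_k|+|\nabla^2\psi_k|\le C_\delta$;
\item for every $f\in C^\infty(M)$ with $|\nabla f|\le\delta^{-1/4}$, at all points where $\lambda_{k+1}\ge\Lambda\lambda_k$,
\[
|A|^2+\D\psi_k\ \ge\ D_k(A)-C_\delta\,\lambda_k\,(1+\|\nabla f\|_{C^2}).
\]
\end{enumerate}
\end{proposition}

\subsection{The local potentials}
Fix $k$ and a chart with $\eps:=\lambda_k\le\eps(\delta)$, where $\eps(\delta)\le\delta$ is a small threshold. Let $G,P,\mu$ be as in Lemma \ref{lem:Killing}. We would like to use $\Phi(G,\mu)$, but $G$ degenerates along singular orbits. We therefore introduce
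\[
H:=G+\delta P,\qquad\vartheta:=\text{the least eigenvalue of }H^{-1}G,\qquad\vartheta_0:=\tfrac12e^{-4/c_1}.
\]
Note that $c\delta I\le H\le CI$.

Every inner product between $\vartheta_0H$ and $H$ gives $\mu$ a norm at most $C/\delta$. So we may fix $\tau=C|\ln\delta|$ such that the condition on $\tau$ in Proposition \ref{prop:Phi} holds for all of them. As $\eps\to0$, the distance from $\mu$ to a compact set of nilpotent Lie brackets tends to zero. By continuity, if $\eps(\delta)$ is small, then $c_1I\le\nabla\Phi\le C_1I$ and $|\Phi|\le C|\ln\delta|$ at all these inner products. Integrating along the geodesic from $G$ to $H$ gives
\begin{equation}\label{eq:GH}
\tfrac12c_1|\ln\vartheta|\ \le\ \Phi(H)-\Phi(G)\ \le\ \tfrac12mC_1|\ln\vartheta|\qquad\text{where }\vartheta\ge\vartheta_0.
\end{equation}

Let $\mathsf{M}(a,b)$ be a smooth convex function, equal to $\max\{a,b\}$ when $|a-b|\ge\frac12$, whose two partial derivatives are nonnegative with sum $1$. Define
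\[
\chi:=\begin{cases}\mathsf{M}\big(\Phi(G),\Phi(H)-1\big)&\text{where }\vartheta>\vartheta_0,\\ \Phi(H)-1&\text{where }\vartheta<2\vartheta_0.\end{cases}
\]
By (\ref{eq:GH}), the two formulas agree on the overlap, and $\chi=\Phi(G)$ where $\vartheta>\vartheta_1:=e^{-1/(mC_1)}$. The \emph{local potential} of the chart is
\[
\psi_k^{\mathrm{loc}}:=\chi+\tfrac12\ln(\lambda_1\cdots\lambda_k),
\]
where the $\lambda_i$ are the constants attached to the chart. In charts with $\lambda_k>\eps(\delta)$ we use the same formula with $\chi:=0$. In all cases $|\chi|\le C|\ln\delta|$ and $\chi=O_\delta(1)$.

\subsection{Away from the singular orbits}
\begin{lemma}\label{lem:regular}
At points where $\vartheta\ge\vartheta_0$,
\[
|A|^2+\D\Phi(G)\ \ge\ D_k(A)-C_\delta\,\eps\,(1+\|\nabla f\|_{C^2}).
\]
\end{lemma}

\begin{proof}
Change basis by a constant matrix so that $G=I$ and $T=\mathrm{diag}(T_i)$ at the given point. The matrix and its inverse are bounded by $C_\delta$. In this proof, all identities hold up to errors bounded by $C_\delta\eps(1+\|\nabla f\|_{C^2})$. Complete $Y_1,\dots,Y_k$ to an orthonormal basis by vectors $e_\alpha$, and regard $T=\sum T_iY_i\otimes Y_i$ as an element of $\mathcal{S}_k$.

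Since the $Y_i$ are almost Killing and almost annihilate $f$,
\[
\tfrac12\langle\nabla f,\nabla G_{ii}\rangle=-\langle\nabla f,\nabla_{Y_i}Y_i\rangle=\nabla^2f(Y_i,Y_i).
\]
Together with (\ref{eq:flow}) and (\ref{eq:chain}), this gives
\begin{equation}\label{eq:first}
\partial_s\Phi(G)-\langle\nabla f,\nabla\Phi(G)\rangle=-\langle A,T\rangle.
\end{equation}
Bochner's formula $\Delta Y_i=-\Rc(Y_i)$ gives $(\Delta-\partial_s)G=2P+G$. By (\ref{eq:chain}),
\begin{equation}\label{eq:second}
(\Delta-\partial_s)\Phi(G)=\sum_e\Hess\Phi(\nabla_eG,\nabla_eG)+\Big\langle T,\tfrac12I+P-\tfrac12\sum_e(\nabla_eG)^2\Big\rangle,
\end{equation}
where $e$ runs over the orthonormal basis. We separate the directions $e_\alpha$ from the directions $Y_j$.

The brackets $[Y_i,Y_j]$ are orthogonal to $e_\alpha$. So $\langle\nabla_\alpha Y_i,Y_j\rangle=-\langle\nabla_{Y_j}Y_i,e_\alpha\rangle$ is symmetric in $i,j$, and it equals $\frac12\nabla_\alpha G_{ij}$. Consequently,
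\[
P_{ii}-\tfrac12\sum_\alpha\big((\nabla_\alpha G)^2\big)_{ii}=\sum_{j,p}\langle\nabla_{Y_j}Y_i,Y_p\rangle^2+\sum_{\alpha,\beta}\langle\nabla_\alpha Y_i,e_\beta\rangle^2.
\]
The last sum is the bundle curvature term. We may discard it because $T_i>0$. We also discard the Hessian terms with $e=e_\alpha$, by convexity.

For $e=Y_j$ we have $\nabla_eG=E_j+E_j^*$, where $E_j$ is the matrix of $\mu(Y_j,\cdot)$. This matrix is nilpotent, and $E_j\cdot\mu$ is negligible by the approximate Jacobi identity. By the change of basis rule,
\[
\Phi\big(e^{tE_j^*}e^{tE_j},\mu\big)=\Phi\big(I,\ e^{tE_j}\mu(e^{-tE_j}\cdot,e^{-tE_j}\cdot)\big),
\]
so the second derivative of the left side at $t=0$ is negligible. Now (\ref{eq:chain}) yields
\[
\Hess\Phi(\nabla_eG,\nabla_eG)=\tfrac12\langle T,[E_j,E_j^*]\rangle.
\]

Fix $i$, and let $x_{jp}=\mu_{ij}^p$ and $y_{jp}=\mu_{jp}^i$. The matrix $x$ is nilpotent and $y$ is skew. Koszul's formula for Killing fields reads $\langle\nabla_{Y_j}Y_i,Y_p\rangle=\frac12(y-x+x^*)_{jp}$. Hence the coefficient of $T_i$ in the remaining terms of (\ref{eq:second}) is
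\[
\tfrac12+\tfrac14|y-x+x^*|^2-\tfrac12|y-x|^2+\tfrac12\big(|y|^2-|x|^2\big)=\tfrac12-\tfrac12|x|^2+\tfrac14|y|^2=\tfrac12+(\Rc_\mu)_{ii},
\]
where we used $\tr x^2=0$. By (\ref{eq:HJ}), $(\Delta-\partial_s)\Phi(G)\ge|T|^2$. With (\ref{eq:first}) we conclude that $|A|^2+\D\Phi(G)\ge|A-T|^2\ge D_k(A)$.
\end{proof}

\subsection{Near the singular orbits}
\begin{lemma}\label{lem:singular}
If $\delta$ is sufficiently small and $|\nabla f|\le\delta^{-1/4}$, then $\D\Phi(H)\ge1$ at all points where $\vartheta\le\vartheta_1$.
\end{lemma}

\begin{proof}
As quadratic forms, $|\partial_sH|\le CH$ and $|\nabla H|\le C\delta^{-1/2}H$. So $|\partial_s\Phi(H)|\le C$ and $|\nabla\Phi(H)|\le C\delta^{-1/2}$, and the terms of $\D\Phi(H)$ other than $\Delta\Phi(H)$ are bounded by $C\delta^{-3/4}$. It suffices to show that for small $\delta$,
\begin{equation}\label{eq:gain}
\delta\,\Delta\Phi(H)\ \ge\ c_1(1-\vartheta_1)^2/(2m).
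\end{equation}

Suppose this fails along a sequence with $\delta\to0$. Change basis so that $H=I$ at the offending point. Then replace $g$ by $\delta^{-1}g$ and $Y_i$ by $\delta^{1/2}Y_i$. The matrix $H$ becomes the matrix $G+P$ of the new fields in the new metric, and $\delta\Delta$ becomes the new Laplacian. Since $\eps\le\delta$, the errors in Lemma \ref{lem:Killing} still tend to zero. So the new fields subconverge smoothly to Killing fields $Y_i(x)=y_i+\Omega_ix$ of $\mathbb{R}^m$ spanning a nilpotent Lie algebra. In the limit, $G+P=I$ and $\tr P\ge1-\vartheta_1$ at the origin.

This algebra is abelian. Indeed, the $\Omega_i$ span a nilpotent subalgebra of $\mathfrak{so}(m)$, so they commute. Thus $[Y_i,Y_j]$ is a constant vector in $\mathrm{im}\,\Omega_i+\mathrm{im}\,\Omega_j$. By nilpotency it is annihilated by powers of the skew matrices $\Omega_i$ and $\Omega_j$, so it lies in their kernels and must vanish. In particular, $\Omega_iy_j=\Omega_jy_i$.

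Decompose $\mathbb{R}^m$ into the common kernel of the $\Omega_i$ and orthogonal planes indexed by $\alpha$, on which $\Omega_i$ acts as $a_{i\alpha}$ times a quarter turn. Put $a_\alpha=(a_{1\alpha},\dots,a_{k\alpha})\ne0$. The last identity says that the component of $y_i$ in the plane $\alpha$ is $a_{i\alpha}z_\alpha$, for some vector $z_\alpha$. At the origin,
\[
P=2\sum_\alpha a_\alpha\otimes a_\alpha,\qquad\Delta H=2P,\qquad\nabla_eH_{ij}=-2\langle e,\Omega_iy_j\rangle.
\]
Moreover, $G+P=I$ implies $(|z_\alpha|^2+2)|a_\alpha|^2\le1$. Therefore
\[
J:=\Delta H-\sum_e(\nabla_eH)^2=4\sum_\alpha\big(1-|a_\alpha|^2|z_\alpha|^2\big)a_\alpha\otimes a_\alpha\ \ge\ 8\sum_\alpha|a_\alpha|^2a_\alpha\otimes a_\alpha.
\]
So $J\ge0$ and $\tr J\ge\frac2m(\tr P)^2\ge\frac2m(1-\vartheta_1)^2$. By (\ref{eq:chain}), convexity, and the bounds $c_1I\le\nabla\Phi(H)\le C_1I$, the left side of (\ref{eq:gain}) has lower limit at least $\frac12c_1\tr J$. This is a contradiction.
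\end{proof}

\subsection{Gluing}
\begin{proof}[Proof of Proposition \ref{prop:potential}]
Since $\mathsf{M}$ is convex, $\D\chi$ is at least a convex combination of $\D\Phi(G)$ and $\D\Phi(H)$. The first has weight zero unless $\vartheta>\vartheta_0$, and the second has weight zero unless $\vartheta\le\vartheta_1$. As $D_k\le1$, Lemmas \ref{lem:regular} and \ref{lem:singular} show that $\psi_k^{\mathrm{loc}}$ satisfies the inequality in (3) in every chart with $\lambda_k\le\eps(\delta)$.

We now average the local potentials. Let $\zeta\ge0$ be an even bump function supported in $(-r,r)$. Given $(x,s)$, a time $\sigma$ and a vector $y\in T_xM$, take the chart at $(\exp_x^{g_\sigma}y,\sigma)$. Evaluate its local potential at time $s$, at the lift of $x$ given by the reversed geodesic. Define $\psi_k(x,s)$ as the mean of these values with weight $\zeta(s-\sigma)\zeta(|y|_{g_\sigma})$. Near the center of any fixed chart, a change of variables turns this into
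\[
\psi_k(x,s)=\int\kappa(x,s;z,\sigma)\,\psi_k^{(z,\sigma)}(x,s)\,dz\,d\sigma.
\]
Here $\psi_k^{(z,\sigma)}$ is the local potential of the neighboring chart at $(\pi(z),\sigma)$. The kernel $\kappa\ge0$ is smooth, has bounded derivatives, and has integral $1$ in $(z,\sigma)$. So $\psi_k$ is smooth, and (1) and (2) follow from Proposition \ref{prop:minima}(3).

Suppose that $\lambda_{k+1}\ge\Lambda\lambda_k$ at the center, with $\Lambda$ large. Then this chart and all its neighbors have $\lambda_k\le\eps(\delta)$. By Proposition \ref{prop:minima}(4), the data $(G,H,\mu)$ of a neighbor agree, up to $O(\lambda_k)$, with those of the central chart after the change of basis $Q$. That change adds $\frac12\ln|\det Q|$ to $\chi$, which exactly cancels the change in $\frac12\ln(\lambda_1\cdots\lambda_k)$. Hence all the local potentials, and so also $\psi_k$, differ from the central one by $O_\delta(\lambda_k)$. This proves (3).
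\end{proof}

\section{Proof of the main results}

\subsection{The entropy inequality}
\begin{proof}[Proof of Theorem \ref{thm:entropy}]
Put $\psi_0:=0$, $\psi:=\sum\theta_k\psi_k$ and $Z:=e^{-\bmu_\psi}$. Let $u=e^{-f}$ be a minimizer at time $s$. We first estimate $f$, with constants independent of $\delta$.

Averaging $-\ln w$ as in \S5.4 gives a smooth function $\varphi$ with $|\varphi+\ln w|+|\nabla\varphi|+|\nabla^2\varphi|\le C$. Thus $|2\psi-\varphi|\le C|\ln\delta|$. Evaluating (\ref{eq:EL}) at a maximum and at a minimum of $f-\varphi$, we obtain
\begin{equation}\label{eq:fbound}
|f+\bmu_\psi-2\psi|\ \le\ C|\ln\delta|\qquad\text{on }M.
\end{equation}
Equation (\ref{eq:EL}) also reads $4\Delta\sqrt u=(\Sc+2\psi-f-\bmu_\psi)\sqrt u$. Apply the Harnack inequality and the interior gradient estimate to this equation in the charts, on balls of radius $r|\ln\delta|^{-1/2}$. They give $|\nabla f|\le C|\ln\delta|^{1/2}$.

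We now fix $\delta=\delta(m,K)$ so small that Proposition \ref{prop:potential} holds and $|\nabla f|\le\delta^{-1/4}$. From here on, constants may depend on $\delta$. Interior estimates for (\ref{eq:EL}) and Proposition \ref{prop:potential}(2) give $\|\nabla f\|_{C^2}\le C$. By (\ref{eq:fbound}),
\[
Zu\ \approx\ w,\qquad\text{and so}\qquad Z\ \approx\ \int_Mw\dvol.
\]

For $k\ge1$, use Proposition \ref{prop:potential}(3) outside $\mathcal{B}_k$ and Proposition \ref{prop:potential}(2) on $\mathcal{B}_k$. This gives $|A|^2+\D\psi_k\ge D_k(A)-C(\mathbf{1}_{\mathcal{B}_k}+\lambda_k)$ everywhere. Also $|A|^2\ge D_0(A)$. Summing with weights $\theta_k$ and using (\ref{eq:sep}),
\[
|A|^2+\D\psi\ \ge\ \tfrac14c_1^2\,\Theta-C\sum_{k=1}^m\theta_k\big(\mathbf{1}_{\mathcal{B}_k}+\lambda_k\big).
\]
By Lemma \ref{lem:deriv}, $Z'=-2\int(|A|^2+\D\psi)Zu\dvol$, and (\ref{eq:entropy}) follows.
\end{proof}

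\subsection{The system of inequalities}
Fix $a\in[0,\frac12]$, and put $L(s):=\min\{a^{-1},1+s\}$, with $a^{-1}=\infty$ if $a=0$. Let $\beta_j:=1-2^{j-m-1}$, so that $2\beta_{j-1}=1+\beta_j$. For $0\le j\le l\le m$, put
\[
w_{j,l}:=\Big((\lambda_1\cdots\lambda_j)\,(\lambda_{j+1}\cdots\lambda_l)^{\beta_j}\Big)^{-(1-a)}.
\]
This is the weight of Theorem \ref{thm:entropy} obtained by placing masses $a$, $(1-a)(1-\beta_j)$ and $(1-a)\beta_j$ at the indices $0$, $j$ and $l$. We have $\Theta\ge c$ if $l>j$, and $\Theta=a$ if $l=j\ge1$. Let $Z_{j,l}$ be the corresponding function, and set $Z_{j,m+1}:=0$ and $Z_{-1,m}:=0$.

\begin{proposition}\label{prop:system}
For $0\le j\le l\le m$ we have $Z_{j,l}(s)\le C\,N(t_0)\,L(s)^j$, with $C$ independent of $a$.
\end{proposition}

\begin{proof}
We first bound the error terms of (\ref{eq:entropy}) pointwise. For the index $j\ge1$,
\[
\big(\mathbf{1}_{\mathcal{B}_j}+\lambda_j\big)\,w_{j,l}\ \le\ C\,w_{j-1,m}.
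\]
For the term $\lambda_j$ this holds because all $\lambda_i<1$ and $\beta_j\le\beta_{j-1}$. On $\mathcal{B}_j$ with $j<m$, we have $\lambda_j\approx\lambda_{j+1}$, so $\lambda_j\lambda_{j+1}^{\beta_j}\approx(\lambda_j\lambda_{j+1})^{\beta_{j-1}}$; now use $w_{j,l}\le w_{j,m}$. On $\mathcal{B}_m$ we have $\lambda_m\approx1$.

For the index $l>j$, we have $\lambda_lw_{j,l}\le w_{j,l-1}$. On $\mathcal{B}_l$ we have $w_{j,l}^2\le Cw_{j,l-1}w_{j,l+1}$ if $l<m$, and $w_{j,m}\le Cw_{j,m-1}$ if $l=m$.

Theorem \ref{thm:entropy} and the Cauchy--Schwarz inequality now give $Z_{0,0}'\le0$ and
\begin{align}
Z_{j,j}'\ &\le\ -c\,aZ_{j,j}+CZ_{j-1,m}&&(j\ge1),\label{eq:diag}\\
Z_{j,l}'\ &\le\ -cZ_{j,l}+C\big(Z_{j,l-1}Z_{j,l+1}\big)^{1/2}+CZ_{j,l-1}+CZ_{j-1,m}&&(l>j).\label{eq:off}
\end{align}

Let $b_l:=b^{(m+1-l)^2}$, with $b>1$ to be chosen, and put $U_j:=\sum_{l=j+1}^mb_lZ_{j,l}$. Since $b_{l-1}b_{l+1}=b^2b_l^2$ and $b_{l-1}\ge b\,b_l$,
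\[
b_l\Big(\big(Z_{j,l-1}Z_{j,l+1}\big)^{1/2}+Z_{j,l-1}\Big)\ \le\ \frac2b\big(b_{l-1}Z_{j,l-1}+b_{l+1}Z_{j,l+1}\big).
\]
For a large $b=b(m,K)$, summing (\ref{eq:off}) therefore gives
\begin{equation}\label{eq:U}
U_j'\ \le\ -cU_j+C\big(Z_{j,j}+Z_{j-1,m}\big).
\end{equation}

At $s=0$, every $Z_{j,l}$ is at most $C\int\V^{-1}\dvol\le CN(t_0)$, by Proposition \ref{prop:minima}(2) and (\ref{eq:N}). We conclude by induction on $j$. The function $Z_{0,0}$ is nonincreasing. If $j\ge1$ and $Z_{j-1,m}\le CN(t_0)L^{j-1}$, then (\ref{eq:diag}) gives $Z_{j,j}\le CN(t_0)L^j$, because $L$ is nondecreasing and $\int_0^se^{-cas'}ds'\le CL(s)$. For each $j\ge0$, (\ref{eq:U}) then gives the same bound for $U_j$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main1} and \ref{thm:main2}]
We claim that for all $s\ge0$ and $a\in[0,\frac12]$,
\begin{equation}\label{eq:master}
\int_M\V^{a-1}\dvol\ \le\ C\,N(t_0)\,\min\{a^{-1},1+s\}^{m-1}.
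\end{equation}
If $\lambda_m(\cdot,s)=\rho$ everywhere, then $\V^{a-1}\approx w_{m-1,m-1}$, and Proposition \ref{prop:system} applies. Otherwise $\diam(M,g_s)<1$ by Proposition \ref{prop:minima}(1), and the left side equals $|M|_{g_s}^a\le C$.

Taking $a=0$ in (\ref{eq:master}) and using (\ref{eq:N}) bounds $N(t)$. The balls of radius $t^{1/2}$ around a maximal separated set cover the connected manifold $M$, so $\diam(M,g(t))\le2t^{1/2}N(t)$. This proves Theorem \ref{thm:main1}.

For Theorem \ref{thm:main2}, take $a=(2+|\ln v|)^{-1}$, so that $v^{-a}\le e$. The first estimate follows from (\ref{eq:N}), and the second from $|\{\V\le v\}|_{g_s}\le v^{1-a}\int_M\V^{a-1}\dvol$.
\end{proof}

\section{Connections with known results}
It is known that the diameter of an immortal flow on a non-geometric three-manifold cannot be $O(t^{1/2})$; see \cite[\S1.4]{Lott26}. Hamilton's estimate for minimal surfaces \cite{Hamilton} gives the quantitative version stated in the introduction.

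\begin{proof}[Proof of Proposition \ref{prop:lower}]
Let $M$ be the double of the exterior of the figure-eight knot. It is aspherical, has positive simplicial volume, and contains an incompressible torus. By \cite{Perelman} and \cite[Theorem 1.1]{Bamler}, a Ricci flow with surgery starting on $M$ is, from some time $t_0$ on, a smooth type-III flow on $M$.

Let $\mathcal{A}(t)$ be the least area of a map homotopic to this torus. It is attained by a branched minimal immersion \cite{SY}, with unit normal $\mathbf{n}$. The Gauss equation, the Gauss--Bonnet theorem and the bound $\Sc\ge-\frac{3}{2(t-t_0)}$ show that the upper right derivative of $\mathcal{A}$ is at most
\[
-\int\big(\Sc-\Rc(\mathbf{n},\mathbf{n})\big)\ \le\ -\frac12\int\Sc\ \le\ \frac{3\mathcal{A}}{4(t-t_0)}.
\]
So $\mathcal{A}(t)=O(t^{3/4})$. By Loewner's inequality, $(M,t^{-1}g(t))$ has a noncontractible loop of length $O(t^{-1/8})$. Its powers are distinct, since $\pi_1(M)$ is torsion free. Hence $\V=O(t^{-1/8})$ at its base point.

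On the other hand, Gromov's isolation theorem \cite{Gromov} says that a closed manifold with Ricci curvature bounded below and all unit balls of sufficiently small volume has zero simplicial volume. So $\V\ge c$ at some other point. By the Bishop--Gromov inequality, $\ln\V$ changes by at most $C(1+d)$ over a distance $d$. The two points are therefore at rescaled distance at least $c\ln t$ for large $t$, and $N(t)\ge c\ln t$. In dimension $m$, take the product of $\lfloor m/3\rfloor$ copies of this flow with a flat torus.
\end{proof}

Finally, Rong \cite[Theorem 0.4]{Rong} proved a lower volume bound for closed manifolds with bounded curvature, bounded diameter and uniformly negative Ricci curvature; see also \cite[\S7]{Huang}. For Einstein manifolds, our estimates control the collapsed part with no diameter bound. Here $\V(x)=|B(x,1)|$.

\begin{corollary}
Let $(M,g)$ be a closed connected $m$-manifold with $\Rc=-\frac12g$ and $|\Rm|\le K$. For $v\in(0,1]$, a $1$-separated subset of $\{\V\ge v\}$ has at most $C|M|(1+|\ln v|)^{m-1}$ points, and
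\[
|\{\V\le v\}|\ \le\ C\,|M|\,v\,(1+|\ln v|)^{m-1},\qquad C=C(m,K).
\]
\end{corollary}

\begin{proof}
The flow $tg$ has $g_s=g$. Choose the same short bases at all times, so that $\int w_{j,l}\dvol$ is independent of $s$. We have $Z_{0,0}\approx|M|$. For $a>0$, letting $s\to\infty$ in (\ref{eq:diag}) and (\ref{eq:U}) removes the initial data, and induction on $j$ gives $\int w_{j,l}\dvol\le C|M|a^{-j}$. If $\lambda_m=\rho$ everywhere, then $\int\V^{a-1}\dvol\le C|M|a^{1-m}$. Otherwise $\diam M<1$, so $|M|\ge c$ by Rong's theorem, and the same bound holds. We conclude as in the proof of Theorem \ref{thm:main2}.
\end{proof}

\end{document}
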